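\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
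\newcommand{\mx}{\mu_{\max}}

\begin{document}

\title[Zariski openness of K\"ahlerness]{Zariski openness of K\"ahlerness and compactness of multiplier subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32G05; Secondary 32J27, 32G10, 32U25}
\keywords{Deformations of complex structures, K\"ahler cone, Fujiki's class $\cC$, multiplier ideals, Douady space}

\begin{abstract}
This paper proves that the K\"ahler condition is open for the analytic Zariski topology in every smooth family of compact complex manifolds in Fujiki's class $\cC$, and that so is the condition for a flat $(1,1)$-class to be K\"ahler. No positivity is assumed on the total space. The main tool is a compactness theorem, in the Douady space, for multiplier ideals on the fibers of a possibly degenerating family.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: main results and background}

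The K\"ahler fibers of a holomorphic family of compact complex manifolds lie over an open subset of the base, by Kodaira--Spencer \cite{KS}. Hironaka \cite{H62} showed that this subset need not be closed. Demailly--P\u{a}un \cite[Conjecture 5.1]{DP} conjectured that, over an irreducible base with one K\"ahler fiber, its complement lies in a countable union of proper analytic subsets. We study whether a countable union is needed at all.

\begin{quest}\label{quest}
Let $\pi:\cX\to S$ be a smooth family of compact complex manifolds. Is the set of $s\in S$ for which $X_s:=\pi^{-1}(s)$ is not K\"ahler a closed analytic subset of $S$?
\end{quest}

Over a disk, the point is to exclude a sequence of isolated non-K\"ahler fibers accumulating at another non-K\"ahler fiber. For Moishezon families one can use sections of a line bundle on the total space. In general there may be no nonzero flat class which is of type $(1,1)$ on all fibers, as one sees already for $K3$ surfaces.

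A \emph{smooth family} is a proper smooth surjective morphism onto a reduced complex space. Its fibers are connected in this introduction, while auxiliary families later on may have disconnected fibers. We call it a \emph{$\cC$-family} if each fiber is in Fujiki's class $\cC$, i.e., is bimeromorphic to a compact K\"ahler manifold. This is a condition on individual fibers: the morphism need not be bimeromorphic to a K\"ahler morphism, even locally.

\subsection{Summary of the main results}
We answer Question \ref{quest} affirmatively for $\cC$-families.

\begin{mthm}\label{main}
Let $\pi:\cX\to S$ be a $\cC$-family.
\begin{enumerate}[(i)]
\item The set $\{s\in S: X_s\text{ is not K\"ahler}\}$ is a closed analytic subset of $S$.
\item Let $a$ be a section of $R^2\pi_*\mathbb R$ which is of type $(1,1)$ on every fiber. Then the set $\{s\in S: a_s\text{ is not a K\"ahler class}\}$ is a closed analytic subset of $S$.
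\end{enumerate}
\end{mthm}

Part (ii) is a transcendental form of the openness of ampleness. Limits of K\"ahler manifolds are conjectured to lie in $\cC$ (see \cite{Li}). We do not prove this, and so we do not settle Question \ref{quest} for arbitrary families. Liu--Shen \cite[Theorem 1]{LS} show that the hypothesis is automatic over a connected manifold as soon as one fiber is K\"ahler with vanishing real first Chern class. Hence:

\begin{cor}
Let $\cX\to S$ be any smooth family over a connected manifold, one of whose fibers is K\"ahler with vanishing real first Chern class. Then the non-K\"ahler fibers are parametrized by a proper closed analytic subset of $S$.
\end{cor}

The K\"ahler cones of the very general fibers extend to a bundle of open cones over the whole base, the \emph{generic K\"ahler cone} of Lemma \ref{cone}. The actual K\"ahler cone may be smaller at a dense set of parameters. Over a curve, these jumps are locally finite inside the generic cone:

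\begin{cor}\label{discrete}
Let $\cX\to S$ be a $\cC$-family with a K\"ahler fiber over a connected Riemann surface, and $\alpha$ a continuous section of its generic K\"ahler cone. Then $\alpha_s$ is a K\"ahler class for all $s$ outside a closed discrete subset of $S$.
\end{cor}

These results depend on the following theorem, which involves neither a K\"ahler nor a class $\cC$ assumption.

\begin{thm}\label{compact}
Let $\varpi:\cY\to M$ be a proper holomorphic map of complex manifolds, $\omega$ a Hermitian form on $\cY$, and $K\subset M$ a compact set. For a regular value $m\in K$ and a quasi-plurisubharmonic function $\varphi$ on $Y_m$ with $dd^c\varphi\ge-\omega|_{Y_m}$, let $W(m,\varphi)\subset Y_m$ be the subspace defined by the multiplier ideal $\cI(\varphi)$. Then the $W(m,\varphi)$ form a relatively compact subset of the Douady space $D(\cY)$.
\end{thm}

It is essential for us that $K$ may contain critical values of $\varpi$.

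\subsection{Strategy of proofs for the main results}
The \emph{first} step detects the failure of a class to be K\"ahler by a map from a compact K\"ahler manifold along which an auxiliary class has negative degree. After a lift to a Grassmann bundle, this negativity also bounds the slopes of the tangent bundle from above. A slope inequality then forces positive currents to have Lelong numbers along the image which are bounded below by a constant independent of the map. This is Section \ref{sec-slopes}.

The \emph{second} step is Theorem \ref{compact}, proved in Section \ref{sec-compact} from a convergence criterion in Appendix \ref{app}. It puts all these images inside the members of finitely many analytic families of smaller dimension.

The \emph{third} step, in Section \ref{sec-open}, repeats the argument on resolutions of those families. When their dimension reaches zero, the non-K\"ahler parameters have been confined to finitely many holomorphic images of lower dimension. A removable singularity theorem gives analyticity.

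\subsection{Background and related works}
For families all of whose fibers are K\"ahler, Demailly--P\u{a}un \cite[Theorem 0.9]{DP} proved that the K\"ahler cones are locally invariant under a natural parallel transport, outside a countable union of analytic subsets. Koll\'ar \cite[Theorem 2]{Ko} proved the Zariski openness of projectivity for morphisms bimeromorphic to projective ones, allowing rational singularities. Theorem \ref{main}.(i) is the K\"ahler counterpart of the smooth case of his theorem.

The closest earlier work is that of Liu--Shen \cite{LS}, which uses the K\"ahler criterion of Hacon--Li--Xie \cite{HLX}. For a $\cC$-family with a K\"ahler fiber over a connected manifold, they put the non-K\"ahler locus in a countable union of locally closed submanifolds of positive codimension. They prove that it is analytic when $h^{2,0}=0$ \cite[Theorems 2 and 7]{LS}. We use the first of these results and remove the condition on $h^{2,0}$ from the second.

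On a fixed K\"ahler manifold, the volumes of Lelong level sets are controlled by Demailly's self-intersection inequality \cite{D92}. Such a bound has no purely local proof, because of the Cornalba--Shiffman example \cite{CS}. Moreover, Monge--Amp\`ere masses can be unbounded on a compact Hermitian manifold \cite{XZ}. Our proof of Theorem \ref{compact} uses instead Douady's privileged polydisks \cite{Do} and a Noetherian saturation argument in the spirit of flattening \cite{H75}. The slope inequality of Proposition \ref{lelong} adapts the local Bergman space method of \cite{D92}.

\section{Preliminaries: K\"ahler cones and multiplier ideals}

\subsection{The generic K\"ahler cone}
Let $\cX\to M$ be a $\cC$-family over a connected manifold. Its fibers satisfy the $\partial\bar\partial$-lemma, so the spaces $H^{1,1}(X_m,\mathbb R)$ form a smooth vector bundle. By harmonic theory for Bott--Chern cohomology, a continuous section of this bundle is represented by a continuous family of smooth closed $(1,1)$-forms. In particular, the K\"ahler classes form an open subset of the bundle.

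\emph{Parallel transport} always refers to the $(1,1)$-projection of the Gauss--Manin connection, along piecewise smooth paths. It commutes with pull-back by morphisms of families, and the first Chern class of a line bundle on $\cX$ is parallel.

\begin{thm}[{\cite[Theorem 2]{LS}, extending \cite[Theorem 0.9]{DP}}]\label{LS}
Suppose that some fiber of $\cX\to M$ is K\"ahler. Then there is a countable union $N$ of locally closed complex submanifolds of positive codimension in $M$ such that the fibers over $M\setminus N$ are K\"ahler, and parallel transport along paths in $M\setminus N$ identifies their K\"ahler cones.
\end{thm}

For disconnected fibers, one applies the cited theorem over the finite \'etale cover of $M$ given by the Stein factorization.

\begin{lemma}\label{cone}
In the situation of Theorem \ref{LS}, there is an open subset $\cK(\cX)=\bigcup_m\cK_m$ of the bundle of real $(1,1)$-classes such that:
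\begin{enumerate}[(i)]
\item $\cK(\cX)$ is invariant under parallel transport along all paths in $M$;
\item $\cK_m$ is the K\"ahler cone of $X_m$ for $m\notin N$;
\item for every $m$, the cone $\cK_m$ contains all K\"ahler classes of $X_m$, and each class in $\cK_m$ contains a closed positive $(1,1)$-current.
\end{enumerate}
\end{lemma}

\begin{proof}
As $N$ has real codimension at least two, Sard's theorem shows that a path with endpoints outside $N$ is a piecewise $C^1$ limit of paths avoiding $N$ with the same endpoints. Transport along it therefore identifies the closures of the two K\"ahler cones, and hence the cones. So transporting one such cone along arbitrary paths defines $\cK(\cX)$ with (i) and (ii). Radial transport in coordinate balls trivializes $\cK(\cX)$, which is thus open.

A K\"ahler class remains K\"ahler under short transports, so it belongs to $\cK(\cX)$ by (i) and (ii). Conversely, a class in $\cK_m$ is a limit of K\"ahler classes on nearby fibers. K\"ahler forms in these classes have bounded mass with respect to a continuous family of Gauduchon metrics. A weak limit is the required current.
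\end{proof}

The next lemma is uniform near degenerate fibers.

\begin{lemma}\label{perturb}
Let $\cX\to M$ be as in Theorem \ref{LS}, and $\alpha$ a continuous section of $\cK(\cX)$. Let $g:\cY\to\cX$ be a proper map from a manifold and $L$ a $g$-ample line bundle. Suppose that $\cY$ restricts to a smooth family $\cY^\circ$ over the complement $M^\circ$ of a proper analytic subset of $M$. Then for each compact $K\subset M$ there is $\eps_0>0$ such that
\[
g^*\alpha_m+\eps c_1(L)\in\cK(\cY^\circ)_m
\qquad\text{for } m\in K\cap M^\circ,\ 0<\eps\le\eps_0 .
\]
\end{lemma}

\begin{proof}
For $m\in M^\circ$, the fiber $Y_m$ is projective over $X_m$. So it lies in $\cC$, and it is K\"ahler if $X_m$ is. Thus $\cK(\cY^\circ)$ is defined.

We may assume that $K$ lies in a coordinate ball. Fix $m_1\in M^\circ\setminus N$ in this ball. The points of $K\cap M^\circ$ can be joined to $m_1$ by paths in $M^\circ$ of bounded length, lying in a fixed compact subset of $M$. The corresponding transports for the family $\cX$ are uniformly bounded, and so are their inverses. Since they preserve $\cK(\cX)$, they carry the classes $\alpha_m$ into a compact set $\Gamma$ of K\"ahler classes on $X_{m_1}$. For a suitable $\eps_0$, the class $g^*\gamma+\eps c_1(L)$ is K\"ahler on $Y_{m_1}$ for all $\gamma\in\Gamma$ and $0<\eps\le\eps_0$. Now transport these classes back along the same paths.
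\end{proof}

\subsection{Some basics on multiplier ideals}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $\log|z|^2$ has Lelong number one at the origin. A quasi-plurisubharmonic (quasi-psh) function is not identically $-\infty$ on any component. Its multiplier ideal $\cI(\varphi)$ consists of the germs $h$ with $|h|^2e^{-\varphi}$ locally integrable. On a manifold of dimension $d$, we use the following standard results of Nadel, Demailly and Skoda; see \cite{D12}.
\begin{enumerate}[(M1)]
\item The ideal $\cI(\varphi)$ is coherent, with nowhere dense zero set. If $\varphi$ is psh on a closed submanifold $U$ of a ball, then $K_U\otimes\cI(\varphi)$ is generated by the holomorphic top forms which are $L^2$ for the weight $e^{-\varphi}$.
\item The order of $\cI(\varphi)$ at $x$ is at most the Lelong number $\nu(\varphi,x)$. It is positive if $\nu(\varphi,x)\ge d$.
\item $\cI\big(\varphi+(d+1)\log|z-x|^2\big)_x\subset\mathfrak m_x\,\cI(\varphi)_x$.
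\end{enumerate}

\begin{thm}[\cite{OT,Ma,D12}]\label{OT}
Let $U$ be a Stein manifold, $\varphi$ a psh function on $U$, and $s:U\to\mathbb C^p$ a bounded holomorphic map which is submersive along $Z=s^{-1}(0)$. For each holomorphic top form $u$ on $Z$ with $\int_Z|u|^2e^{-\varphi}<\infty$, there is a holomorphic top form $\tilde u$ on $U$, equal to $u\wedge ds_1\wedge\dots\wedge ds_p$ along $Z$, such that
\[
\int_U|\tilde u|^2e^{-\varphi}\le C\int_Z|u|^2e^{-\varphi}.
\]
The constant $C$ depends only on $p$ and on a bound for $|s|$.
\end{thm}

\section{Slopes and Lelong numbers}\label{sec-slopes}

\subsection{Tests of negative degree}

\begin{defn}
A \emph{test} on a compact complex manifold $Y$ is a meromorphic map $f:Z\dashrightarrow Y$ from a connected compact K\"ahler manifold $(Z,\kappa)$ of dimension $k\ge1$. Choose a smooth modification $p:Z'\to Z$ on which $f$ becomes a holomorphic map $f'$. The \emph{image} of the test is $f'(Z')$. For a class $b\in H^2(Y,\mathbb R)$ and a vector bundle $\cE$ on $Y$, set
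\[
\deg_f b=\int_{Z'}f'^*b\wedge p^*\kappa^{k-1},\qquad f^*\cE=(p_*f'^*\cE)^{**}.
\]
\end{defn}

Exceptional divisors of $p$ have degree zero against $p^*\kappa^{k-1}$, so the $\kappa$-degree of $f^*\cE$ is $\deg_fc_1(\cE)$. We write $\mx$ for the largest Harder--Narasimhan slope with respect to $\kappa$. As a consequence of Bando--Siu \cite{BS}, it is additive under reflexive tensor products. A test along which some class has nonzero degree is nonconstant.

\begin{lemma}\label{negative}
Let $X$ be a connected manifold of positive dimension in $\cC$, and $\alpha\in H^{1,1}(X,\mathbb R)$ a class which is not K\"ahler. Let $Y$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E$. For $\tau>0$, put $b=\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha-\tau[E]$. Then there is a test $f$ on $Y$ with $\deg_fb<0$.
\end{lemma}

\begin{proof}
We first show that $b$ is not nef. Otherwise $\alpha-\tau[E_x]$ is nef on the blow-up of $X$ at any point $x$. If $V\subset X$ is irreducible of dimension $k\ge1$, taking $x$ to be a smooth point of $V$ gives $\alpha^k\cdot V\ge\tau^k>0$. Let $\theta\in\alpha$ be a smooth form and $\omega$ a Hermitian form. For each $\eps>0$, nefness on the blow-up provides a $(\theta+\eps\omega)$-psh function which is smooth outside $x$ and tends to $-\infty$ at $x$. The regularized maximum of two such functions with different poles is smooth. So $\alpha$ is nef. It contains a K\"ahler current, by \cite[Theorem 0.5]{DP} applied on a K\"ahler modification. Collins--Tosatti \cite[Theorem 1.1]{CT} show that the non-K\"ahler locus of a nef and big class on a compact complex manifold is the union of the positive-dimensional subvarieties on which its volume vanishes. Here this locus is empty, so $\alpha$ is K\"ahler, a contradiction.

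Let $Y'\to Y$ be a modification with a K\"ahler class $\kappa'$. Nefness is invariant under pull-back by surjective maps \cite{Pa}, so $b$ is not nef on $Y'$. Choose $\lambda>0$ such that $\gamma=b+\lambda\kappa'$ is nef but not K\"ahler. By the numerical criterion of \cite{DP}, there is an irreducible $V\subset Y'$ of dimension $k\ge1$ with $\gamma^k\cdot V=0$. Let $j\le k-1$ be the largest integer with $\gamma^j\kappa'^{k-j}\cdot V>0$. As $\eta\to0^+$,
\[
b\,(\gamma+\eta\kappa')^{k-1}\cdot V
=-\lambda\binom{k-1}{j}\big(\gamma^j\kappa'^{k-j}\cdot V\big)\,\eta^{k-1-j}+O(\eta^{k-j}).
\]
Fix $\eta$ for which this is negative. Take for $Z$ a K\"ahler resolution of $V$, and for $\kappa$ a K\"ahler form whose class is close to the pull-back of $\gamma+\eta\kappa'$.
\end{proof}

\begin{lemma}\label{grass}
Let $f$ be a test on a connected manifold $Y$ with $\deg_fb<0$, and let $\eps>0$. For $0\le i\le\dim Y$, let $P_i\to Y$ be the Grassmann bundle of $i$-planes in $T_Y$. Let $L_i$ be the dual of the determinant of its tautological subbundle, and put $\beta_i=b+\eps c_1(L_i)$. Then for some $i$, the test $f$ lifts to a test $\hat f$ on $P_i$ with
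\[
\deg_{\hat f}\beta_i<0,\qquad \mx(\hat f^*T_{P_i})\le\eps^{-1}|\deg_{\hat f}\beta_i|.
\]
\end{lemma}

\begin{proof}
Put $\mu=\mx(f^*T_Y)$. If $\mu\le0$, take $i=0$. Otherwise the maximal destabilizing subsheaf $\cF\subset f^*T_Y$, of rank $i\ge1$, defines a meromorphic lift $\hat f$ to $P_i$. One has $\deg_{\hat f}\beta_i=\deg_fb-\eps i\mu$. Outside codimension two, the relative tangent bundle of $P_i\to Y$ pulls back to $\cH om(\cF,f^*T_Y/\cF)$, all of whose slopes are negative. Hence $\mx(\hat f^*T_{P_i})\le\mu$.
\end{proof}

\subsection{A lower bound for Lelong numbers}
The feature of the next inequality is that the volume of the test does not appear.

\begin{prop}\label{lelong}
Let $T$ be a closed positive $(1,1)$-current with class $b$ on a compact complex manifold $Y$ of dimension $d$. Let $f$ be a test with image $V$, and $\nu=\min_{x\in V}\nu(T,x)$. Then
\[
\deg_fb\ge-\nu\max\{\mx(f^*\Omega^1_Y),0\}.
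\]
\end{prop}

\begin{proof}
Write $T=\theta+dd^c\varphi$ with $\theta$ smooth. Choose finitely many coordinate balls $U_j''\Subset U_j'\Subset U_j$ such that the $U_j''$ cover $Y$ and $\theta=dd^c\rho_j$ near $\overline U_j$. For an integer $l\ge1$, let $H_j$ be the Hilbert space of holomorphic functions on $U_j$ which are $L^2$ for $e^{-l(\rho_j+\varphi)}$. The constants $C_1,C_2,C_3$ below are independent of $l$.

Let $q$ be the least order of $\cI=\cI(l\varphi)$ at a point of $V$. By (M2), $q\le l\nu$. For $x\in V$, the Taylor term of degree $q$ defines an $\cO$-linear map $\cI_x\to\mathrm{Sym}^qT_x^*Y$. Denote its image by $G_x$. The pull-backs of these Taylor terms generate a coherent subsheaf
\[
\cG\subset\mathrm{Sym}^qf'^*\Omega_Y^1
\]
on $Z'$, of some rank $e\ge1$. Its fiber at a general point $z$ is $G_{f'(z)}$. By (M1), $H_j$ surjects onto $G_x$ for $x\in V\cap U_j$, and so induces a quotient norm $|\cdot|_j$ on it. We claim that
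\begin{equation}\label{compare}
|v|_j^2\,e^{l\rho_j(x)}\le e^{C_1}|v|_{j'}^2\,e^{l\rho_{j'}(x)}
\qquad\text{for } x\in V\cap U_j'\cap U_{j'}',\ v\in G_x .
\end{equation}
On a ball of fixed radius about $x$, write $\rho_j-\rho_{j'}=\log|h|^2$ with $h$ a holomorphic unit. Let $g\in H_{j'}$ represent $v$, and let $\chi$ be a cut-off function in this ball, equal to one on the ball of half the radius. Solve $\bar\partial u=h^lg\,\bar\partial\chi$ on $U_j$ by H\"ormander's theorem with weight $l(\rho_j+\varphi)+(d+1)\log|z-x|^2$. The function $\chi h^lg-u$ lies in $H_j$, with norm at most a fixed multiple of $\|g\|$. By (M3), $u\in\mathfrak m_x\cI_x$, so this function represents $h(x)^lv$. This proves \eqref{compare}.

Fix a smooth metric $\|\cdot\|$ on the line bundle $\det\cG$, with Chern form $\Theta$. Let $(\sigma_i)$ be the sections of $\cG$ over $f'^{-1}(U_j)$ given by an orthonormal basis of $H_j$, and set
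\[
w_j=\log\sum_{i_1<\dots<i_e}\|\sigma_{i_1}\wedge\dots\wedge\sigma_{i_e}\|^2-el\,\rho_j\circ f' .
\]
Then $dd^cw_j\ge-\Theta-el\,f'^*\theta$. At a general point, the sum is the ratio of $\|\cdot\|^2$ to the determinant of the quotient metric. So \eqref{compare} gives $w_j\le w_{j'}+C_1e$ on $f'^{-1}(U_j'\cap U'_{j'})$.

Choose $\chi_j\ge0$ smooth with compact support in $U_j'$ and equal to one on $U_j''$. The function
\[
w(z)=\max_{j:\,f'(z)\in U_j'}\big(w_j(z)+(C_1+1)e\,\chi_j(f'(z))\big)
\]
is quasi-psh on $Z'$. For a fixed Hermitian form $\omega$ on $Y$, it satisfies
\[
dd^cw\ge-\Theta-el\,f'^*\theta-C_2e\,f'^*\omega .
\]
Integrating against $p^*\kappa^{k-1}$ and dividing by $el$, we obtain
\[
\deg_fb\ge-\frac{\deg\cG}{el}-\frac{C_3}{l}\ge-\frac ql\,\mx(f^*\Omega_Y^1)-\frac{C_3}{l}.
\]
Since $0\le q/l\le\nu$, the result follows on letting $l\to\infty$.
\end{proof}

\section{Compactness of multiplier subspaces}\label{sec-compact}

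\subsection{Systems of ideals}
Let $\cY$ be a complex manifold. Let $\cA$ be the sheaf whose germs at $x$ are uniformly bounded sequences $f=(f_n)$ of holomorphic functions on a common neighborhood of $x$. Sequences which agree for large $n$ are identified.

Suppose that $\Lambda_n\subset\cO(U)$, $n\ge1$, are nonempty sets of functions with a common bound. Denote by $\langle\Lambda\rangle\subset\cA|_U$ the subsheaf of sequences which can locally be written as
\[
f_n=\sum_{i=1}^\infty a_{n,i}\,g_{n,i},\qquad g_{n,i}\in\Lambda_n,\qquad \sum_i\sup|a_{n,i}|\le C,
\]
where the $a_{n,i}$ are holomorphic, and the neighborhood and $C$ are independent of $n$.

\begin{defn}
A \emph{system} for a sequence $(\cI_n)$ of coherent ideals on $\cY$ is a subsheaf $\cS\subset\cA$ with the following properties.
\begin{enumerate}[(i)]
\item Locally $\cS=\langle\Lambda\rangle$, where $\Lambda_n$ generates $\cI_n$ for large $n$.
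\item Outside one compact subset of $\cY$, one has $\cS=\cA$ and $\cI_n=\cO_\cY$ for all $n$.
\end{enumerate}
\end{defn}

The following criterion is proved in Appendix \ref{app}.

\begin{prop}\label{criterion}
If $(\cI_n)$ admits a system, then after passing to a subsequence:
\begin{enumerate}[(i)]
\item the subspaces defined by the $\cI_n$ converge in $D(\cY)$;
\item locally there is a convergent sequence of finite rows $F_n$ of generators of $\cI_n$ such that each germ $f\in\cA$ with $f_n\in\cI_n$ is of the form $f_n=F_na_n$ with $(a_n)$ bounded.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{compact}}
The Douady space has countable topology \cite{Fu}. So it suffices to extract a convergent subsequence from any sequence $W(m_n,\varphi_n)$. We may assume that $M$ is a ball with coordinates $t$, that $m_n$ converges in $M$, and that $\varphi_n\le0$. Put $Y_n=Y_{m_n}$, and let $\cI_n\subset\cO_\cY$ be the ideal of $W(m_n,\varphi_n)$. We construct a system for $(\cI_n)$.

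The components of $t\circ\varpi-t(m_n)$ define a system for the ideals of the reduced fibers $Y_n$. Apply Proposition \ref{criterion}.(ii) to it and pass to a subsequence. Locally we obtain bounded rows $F_n$ such that every bounded sequence vanishing on the $Y_n$ is a bounded combination of the entries of $F_n$.

Let $\mu_n$ be the measure on $Y_n$ obtained by dividing a fixed volume form of $\cY$ by the Euclidean volume form of $M$. Define $\cS\subset\cA$ by requiring that $\int|f_n|^2e^{-\varphi_n}d\mu_n$ be bounded, the integrals being taken over the part of $Y_n$ in a fixed neighborhood of the given point. Outside a compact set $\cS=\cA$, so it remains to find local generators.

Take small coordinate balls $U'\Subset U$ in $\cY$, with coordinates $z$. On $Y_n\cap U$, the measure $\mu_n$ is uniformly comparable to $|dz/dt|^2$, where $dz/dt$ is the relative holomorphic volume form. Also $\varphi_n+A|z|^2$ is psh there, for some $A$ independent of $n$. Let $H_n$ be the space of holomorphic functions on $Y_n\cap U$ which are $L^2$ for $e^{-\varphi_n}\mu_n$. Since $\varphi_n\le0$, Theorem \ref{OT} with $s=t\circ\varpi-t(m_n)$ and trivial weight extends each element of the unit ball of $H_n$ to $U$, with a uniform bound on $U'$. Let $\Lambda_n$ consist of these extensions and of the entries of $F_n$. By (M1), $\Lambda_n$ generates $\cI_n$ on $U'$, and clearly $\langle\Lambda\rangle\subset\cS|_{U'}$.

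Conversely, let $f\in\cS_x$ with $x\in U'$, and let $B$ be a small ball about $x$. Apply Theorem \ref{OT} on $(Y_n\cap U)\times B$ with $s(z,y)=y-z$. It gives holomorphic functions $G_n(z,y)$ such that $G_n(z,z)=f_n(z)$ on $Y_n\cap B$ and
\[
\int_B\int_{Y_n\cap U}|G_n(z,y)|^2e^{-\varphi_n(z)}\,d\mu_n(z)\,d\lambda(y)\le C ,
\]
where $\lambda$ is the Lebesgue measure. Expand $G_n=\sum_I(y-x)^Ig_{n,I}(z)$. The Cauchy estimates give $\|g_{n,I}\|_{H_n}\le R^{|I|+1}$ for some $R$ independent of $n$ and $I$. Extend $R^{-|I|-1}g_{n,I}$ to $\tilde g_{n,I}\in\Lambda_n$. The series
\[
\sum_IR^{|I|+1}(z-x)^I\,\tilde g_{n,I}(z)
\]
defines a germ of $\langle\Lambda\rangle$ at $x$ and agrees with $f_n$ on $Y_n$. Its difference with $f_n$ is bounded and vanishes on $Y_n$, so it is a bounded combination of the entries of $F_n$. Thus $f\in\langle\Lambda\rangle_x$.

Hence $\cS$ is a system, and Proposition \ref{criterion}.(i) completes the proof.\qed

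\section{Zariski openness of K\"ahlerness}\label{sec-open}

Theorem \ref{main} is local on the base. So in this section $S$ is a closed analytic subset of an open set in a complex vector space. Base change of a family is denoted by a subscript.

\subsection{Thin sets}
The \emph{rank} of a holomorphic map $u:M\to S$ from a connected manifold is the generic rank of $du$. A \emph{piece} of rank $r$ is a set $u(K)$, where $u$ has rank $r$ and $K\subset M$ is compact. A subset of $S$ is \emph{$r$-thin} if it lies in a finite union of pieces of rank less than $r$. By resolution of singularities, a compact subset of a complex space $A$ is a finite union of images of compact subsets of connected manifolds, which map to $A$ and have dimension at most $\dim A$. We use this without further comment.

A piece need not lie in an analytic subset of the same dimension. The following lemma is what allows us to work with pieces nevertheless.

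\begin{lemma}\label{analytic}
Let $B\subset S$ and $s_0\in S$. Suppose that, near $s_0$, the set $B$ is contained in a finite union of pieces $u_i(K_i)$ with $u_i(M_i)\subset B$. Then $B$ is a closed analytic subset near $s_0$.
\end{lemma}

\begin{proof}
We treat more generally the case where $B=A\cup\bigcup_iu_i(K_i)$ near $s_0$, with $A$ analytic, $u_i(M_i)\subset B$, and all ranks at most $r$. We use induction on $r$, the case $r=0$ being clear.

Subdivide the $K_i$ and discard the pieces which miss $s_0$. We may then assume that each $u_i$ maps into the open set where $A$ is defined. We also discard those which map into $A$. Set
\[
M_i'=\{\operatorname{rank}du_i<r\}\cup u_i^{-1}(A),\qquad Z=\bigcup_iu_i(K_i\cap M_i').
\]
Where $du_i$ has rank $r$, the map $u_i$ is locally a submersion onto a connected $r$-dimensional manifold. By the identity theorem this manifold is not contained in $A$. So $u_i$ has rank less than $r$ on $M_i'$. Thus the compact set $Z$ is a finite union of pieces of rank less than $r$ whose manifolds map into $B$. In particular, its Hausdorff measure $\cH^{2r-1}(Z)$ is zero.

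Let $\Omega$ be a small ambient neighborhood of $s_0$, and $B'=\Omega\cap\bigcup_iu_i(K_i)\setminus Z$. This set is closed in $\Omega\setminus Z$ and misses $A$, so it coincides with $B$ near each $y\in B'$. Apply the constant rank theorem along the compact sets $K_i\cap u_i^{-1}(y)$. It shows that near $y$ the set $B'$ lies in finitely many $r$-dimensional submanifolds through $y$, each of which lies in $B$. Hence $B'$ is analytic of pure dimension $r$ in $\Omega\setminus Z$. Since $\cH^{2r-1}(Z)=0$, Shiffman's theorem \cite{Sh} says that $\overline{B'}$ is analytic in $\Omega$. Now $B=(A\cup\overline{B'})\cup Z$ near $s_0$, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{basechange}
Let $\cP\to S$ be a $\cC$-family, and $u:M_0\to S$ a map of rank $r\ge1$ such that $\cP_{M_0}$ has a K\"ahler fiber. Let $h:M\to M_0$ be a map from a connected manifold such that $u\circ h$ also has rank $r$. Then $\cP_M$ has a K\"ahler fiber, and $\cK(\cP_M)=h^*\cK(\cP_{M_0})$.
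\end{lemma}

\begin{proof}
Let $N_0\subset M_0$ be the null set where the generic K\"ahler cone differs from the actual, possibly empty, K\"ahler cone. Where $du$ has rank $r$, write $u$ locally as a projection $U'\times U''\to U'$ followed by an embedding. Parallel transport along $U''$ is trivial, so $N_0$ is locally the product of $U''$ with a null subset of $U'$. The image of the locus where $du$ has smaller rank is also $\cH^{2r}$-null. Hence $\cH^{2r}(u(N_0))=0$.

Since $u\circ h$ has rank $r$, it follows that $h^{-1}(N_0)$ is a null set in $M$. So $\cP_M$ has K\"ahler fibers, and the two cones in the statement agree at almost every point. By parallel transport they agree everywhere.
\end{proof}

\subsection{Descent on the dimension}
Fix $\cP$, $u:M_0\to S$ and $r$ as in Lemma \ref{basechange}. Fix also a continuous section $\beta$ of $\cK(\cP_{M_0})$ and a constant $C_0>0$. We call a test $f$ on a fiber $P_m$, $m\in M_0$, \emph{bad} if
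\begin{equation}\label{bad}
\deg_f\beta_m<0\qquad\text{and}\qquad\mx(f^*T_{P_m})\le C_0|\deg_f\beta_m|.
\end{equation}
The same terminology is used after base change.

\begin{prop}\label{descent}
Let $h:M\to M_0$ be a holomorphic map from a connected manifold, $K\subset M$ a compact set, $\cV\subset\cP_M$ a closed analytic subset, and $d\ge0$ an integer. Then the set
\[
A=\{m\in K:\ \dim V_m\le d\ \text{and $V_m$ contains the image of a bad test}\}
\]
has $r$-thin image in $S$.
\end{prop}

\begin{proof}
We use induction on $d$ and, for fixed $d$, on $\dim M$. For $d=0$ the set $A$ is empty, as bad tests are nonconstant. If $u\circ h$ has rank less than $r$, in particular if $\dim M=0$, there is nothing to prove. So by Lemma \ref{basechange} we may assume that $\beta$ pulls back to a section of $\cK(\cP_M)$. By induction on $\dim M$, we may ignore the points of $A$ in any given proper analytic subset of $M$.

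\smallskip
\noindent\emph{Step (I). Resolution of $\cV$.}
Only finitely many irreducible components of $\cV$ meet the preimage of $K$, and the image of a test is irreducible. So we may assume that $\cV$ is irreducible, and then that it maps onto $M$. We may also assume that its general fiber has dimension at most $d$, since otherwise $A$ is empty.

Let $\cV_1$ be the singular locus of $\cV$, and shrink $M$ around $K$. There is a resolution $g:\cY\to\cV$ which is an isomorphism outside $\cV_1$, with an effective divisor $E$ lying over $\cV_1$ such that $-E$ is $g$-ample. Outside a proper analytic subset of $M$, the map $\cY\to M$ is smooth and $\dim V_{1,m}<d$. Let $M^\circ$ be the complement of this subset.

The case $d-1$, applied to $\cV_1$, takes care of the points of $K\cap M^\circ$ with a bad test whose image lies in $V_{1,m}$. It remains to consider $m\in K\cap M^\circ$ with a bad test whose image lies in $V_m$ but not in $V_{1,m}$. Such a test lifts to a test on $Y_m$, still denoted by $f$, with $\deg_f[E]\ge0$.

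\smallskip
\noindent\emph{Step (II). A uniform Lelong number.}
Choose an integer $c>0$ such that $L=-cE-K_{\cY}$ is $g$-ample. By Lemma \ref{perturb}, there is $0<\eps\le(2dC_0)^{-1}$ such that
\[
b_m:=g^*\beta_m+\eps c_1(L)\in\cK(\cY^\circ)_m\qquad\text{for all } m\in K\cap M^\circ .
\]
The classes $\beta_m$ have continuously varying representatives over all of $M$, and $L$ has a smooth metric on all of $\cY$. So the $b_m$ have smooth representatives $\theta_m\le\omega|_{Y_m}$, for one Hermitian form $\omega$ on $\cY$. By Lemma \ref{cone}.(iii) and the $\partial\bar\partial$-lemma, there are quasi-psh functions $\varphi_m$ with $\theta_m+dd^c\varphi_m\ge0$.

Let $f$ be a lifted bad test, and put
\[
\delta=-\deg_fg^*\beta_m>0,\qquad x=\deg_fc_1(K_{Y_m})+dC_0\delta .
\]
The map $T_{Y_m}\to g^*T_{P_m}$ is injective at the general point of the image of $f$. So by \eqref{bad}, all slopes of $f^*T_{Y_m}$ are at most $C_0\delta$. Counted with multiplicity there are at most $d$ of them, and their sum is $-\deg_fc_1(K_{Y_m})$. Therefore
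\[
x\ge0\qquad\text{and}\qquad\mx(f^*\Omega^1_{Y_m})\le x .
\]
On the other hand, $K_\cY$ restricts to $K_{Y_m}$, so
\[
\deg_fb_m\le-\delta-\eps\deg_fc_1(K_{Y_m})\le-\tfrac12\delta-\eps x .
\]
Let $\nu$ be the least Lelong number of $\varphi_m$ on the image of $f$. Proposition \ref{lelong} gives $\nu x\ge\frac12\delta+\eps x$, whence $\nu>\eps$. By (M2), the image of $f$ lies in the subspace $W_m\subset Y_m$ defined by $\cI\big((d/\eps)\varphi_m\big)$. This subspace has dimension less than $d$.

\smallskip
\noindent\emph{Step (III). New families.}
By Theorem \ref{compact} with the form $(d/\eps)\omega$, the pairs $(m,W_m)$ lie in a compact subset of $M\times D(\cY)$. Cover this subset by the images of finitely many compact sets $K_i$ in connected manifolds $M_i$ mapping to $M\times D(\cY)$. The universal subspace and the proper map $g$ define closed analytic subsets $\cV^{(i)}\subset\cP_{M_i}$, whose fiber at a point over $(m,W)$ is $g(W\cap Y_m)$. At a point of $K_i$ over $(m,W_m)$, this fiber has dimension less than $d$ and contains the image of the original bad test. The case $d-1$, applied to each $\cV^{(i)}$, finishes the proof.
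\end{proof}

\begin{prop}\label{key}
Let $\cX\to S$ be a $\cC$-family with connected fibers, and $u:M\to S$ a map of rank $r\ge1$ such that $\cX_M$ has a K\"ahler fiber. Let $\alpha$ be a continuous section of $\cK(\cX_M)$. For each compact $K\subset M$, the set $\{m\in K:\alpha_m\text{ is not K\"ahler}\}$ has $r$-thin image in $S$.
\end{prop}

\begin{proof}
We may assume that the fibers have positive dimension. Let $\cY\to S$ be the blow-up of $\cX\times_S\cX$ along the diagonal, with exceptional divisor $E$. Let $\cP_i\to S$ be the Grassmann bundles of the relative tangent bundle of $\cY$, with the line bundles $L_i$ of Lemma \ref{grass}. All these are $\cC$-families.

By Lemma \ref{cone}, the class $\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha$ is a section of $\cK(\cX_M\times_M\cX_M)$, since its transport to a very general fiber is K\"ahler. Apply Lemma \ref{perturb} twice, shrinking $M$ around $K$. We get $\tau,\eps>0$ such that
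\[
b=\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha-\tau[E]\qquad\text{and}\qquad\beta_i=b+\eps c_1(L_i)
\]
are sections of $\cK(\cY_M)$ and $\cK(\cP_{i,M})$, respectively. If $\alpha_m$ is not K\"ahler, Lemmata \ref{negative} and \ref{grass} give a test on some $P_{i,m}$ which is bad for $\beta_i$ and $C_0=\eps^{-1}$. Now apply Proposition \ref{descent} for each $i$, with $h$ the identity, $\cV=\cP_{i,M}$, and $d$ the dimension of the fibers.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $B\subset S$ be the set in (i) or in (ii). We claim that if $u(K)$ is a piece of rank $r$ with $u(M)\not\subset B$, then $B\cap u(K)$ is $r$-thin.

For $r=0$ this set is empty, so let $r\ge1$. The family $\cX_M$ has a K\"ahler fiber, and $\cK(\cX_M)$ is defined. In case (i), cover $K$ by finitely many compact subsets of coordinate balls, and choose on each ball a continuous section $\alpha$ of $\cK(\cX_M)$. In case (ii), take $\alpha=u^*a$. It is parallel and K\"ahler at one point, so it is a section of $\cK(\cX_M)$ by Lemma \ref{cone}. In both cases $\alpha_m$ is not K\"ahler when $u(m)\in B$. Proposition \ref{key} proves the claim.

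Given $s_0\in S$, cover a neighborhood of $s_0$ by finitely many pieces. Keep those with $u(M)\subset B$. Replace each of the others by finitely many pieces of smaller rank covering $B\cap u(K)$, and repeat. The process ends after finitely many steps, and then $B$ satisfies the hypothesis of Lemma \ref{analytic}. So $B$ is a closed analytic subset near $s_0$.\qed

\begin{proof}[Proof of Corollary \ref{discrete}]
Apply Proposition \ref{key} to the identity map of a coordinate disk. A $1$-thin set is finite.
\end{proof}

\appendix
\section{Convergence in the Douady space}\label{app}

We prove Proposition \ref{criterion}. The index $n$ is often omitted, and sequences are considered for large $n$ only. For a bounded sequence $\eps=(\eps_n)$ of nonnegative numbers, $f=O(\eps)$ means that $|f_n|\le C\eps_n$ on a fixed neighborhood of the point or compact set in question. These sequences form a subsheaf $\cA(\eps)\subset\cA$. It is a direct limit of sheaves of holomorphic functions with values in $\ell^\infty$-spaces. By the Dolbeault--Grothendieck lemma it therefore has no higher cohomology on a \emph{box}, i.e., a product of compact rectangles.

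For a compact polydisk $P$, let $B(P)$ be the Banach algebra of continuous functions on $P$ which are holomorphic inside. Let $\cJ$ be a coherent ideal near $P$, and
\begin{equation}\label{resolution}
0\to\cO^{l_s}\xrightarrow{d_s}\cdots\xrightarrow{d_2}\cO^{l_1}\xrightarrow{d_1}\cO^{l_0}=\cO
\end{equation}
a resolution of $\cO/\cJ$. One calls $P$ \emph{privileged} if there are closed subspaces $C_i\subset B(P)^{l_i}$ such that $d_i$ is bounded below on $C_i$ for $i\ge1$, and
\begin{equation}\label{split}
B(P)^{l_i}=d_{i+1}C_{i+1}\oplus C_i\qquad(i\ge0).
\end{equation}
This does not depend on the resolution, and every point has arbitrarily small privileged polydisk neighborhoods \cite[\S\,7]{Do}. Both properties persist, with uniform bounds, when the $d_i$ are replaced by nearby operators.

Let $\tau$ be a sequence tending to zero, and $i\ge1$. Suppose that $\tilde d_i\to d_i$ and $\tilde d_{i+1}\to d_{i+1}$ near a point, with $\tilde d_i\tilde d_{i+1}=O(\tau)$. Decomposing a bounded sequence $a$ by the perturbed form of \eqref{split} on a small privileged polydisk shows that, for $\eta\ge\tau$,
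\begin{equation}\label{exact}
\tilde d_ia=O(\eta)\quad\Longrightarrow\quad a=\tilde d_{i+1}b+O(\eta)\ \text{ with }\ \|b_n\|\le C\|a_n\| .
\end{equation}

A sequence of rows $F$ converging to $d_1$ is \emph{$\tau$-flat} at $x$ if every relation among the entries of $d_1$ at $x$ is the limit of a sequence $p$ with $Fp=O(\tau)$. This is an open condition on $x$. The next lemma is a version of Cartan's amalgamation of syzygies; compare \cite[\S\,8]{Do}.

\begin{lemma}\label{glue}
Let \eqref{resolution} be given near a box $Q$. Let $F\to d_1$ near $Q$, with $F$ $\tau$-flat at each point of $Q$.
\begin{enumerate}[(i)]
\item There is a sequence $\tilde d_2\to d_2$ near $Q$ with $F\tilde d_2=O(\tau)$.
\item Let $\tau\le\eps\le1$ and $g=O(\eps)$ near $Q$. If $g\in F\cA^{l_1}+\cA(\tau)$ at every point of $Q$, then $g=Fa+O(\tau)$ near $Q$ with $a=O(\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
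Call a \emph{lifting} a collection of sequences $\tilde d_i\to d_i$ with $\tilde d_1=F$ and $\tilde d_i\tilde d_{i+1}=O(\tau)$. Liftings exist locally. Indeed, $\tilde d_2$ is given by $\tau$-flatness. Suppose that $\tilde d_{i+1}$ has been found, and let $p$ be a column of $d_{i+2}$. Applying \eqref{exact} to $a=\tilde d_{i+1}p\to0$ gives $b\to0$ with $\tilde d_{i+1}(p-b)=O(\tau)$. These columns $p-b$ define $\tilde d_{i+2}$.

By \eqref{exact}, a lifting near a box makes the sheaves $(\cA(\eps)/\cA(\tau))^{l_i}$ into a bounded complex which is exact at each $i\ge1$. Its terms are acyclic on the box. Hence its complex of sections is exact at each $i\ge1$, and the sections of the image sheaf of $F$ are images of sections.

Let $d'$ and $d''$ be liftings near two boxes $Q'$ and $Q''$ with a common face. Choose $\eps\ge\tau$ tending to zero such that both differ from $d$ by $O(\eps)$. Near $Q'\cap Q''$ we construct matrices $g_i=1+O(\eps)$, with $g_0=1$ and $g_1=1$, such that
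\[
d_i'g_i=g_{i-1}d_i''+O(\tau).
\]
If $g_i$ has been found, then $g_id''_{i+1}-d'_{i+1}$ is $O(\eps)$ and is killed by $d_i'$ modulo $O(\tau)$. So it equals $d'_{i+1}y+O(\tau)$ with $y=O(\eps)$, and we put $g_{i+1}=1+y$.

Cartan's lemma on matrices close to the identity \cite[Chapter III]{GR} gives $g_i=(g_i')^{-1}g_i''$, with $g_i'\to1$ near $Q'$ and $g_i''\to1$ near $Q''$. For $i=0,1$ we take both factors to be the identity. The liftings $g'_{i-1}d_i'(g_i')^{-1}$ and $g''_{i-1}d_i''(g_i'')^{-1}$ then differ by $O(\tau)$. As $H^1(Q'\cup Q'',\cA(\tau))=0$, they can be corrected to a lifting near $Q'\cup Q''$.

Subdividing $Q$ and gluing repeatedly, we get a lifting near $Q$. This proves (i). In (ii), \eqref{exact} with $\eta=\eps$ shows that locally $g=Fa+O(\tau)$ with $a=O(\eps)$. The second paragraph gives the same near $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
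Let $\cS$ be a system for $(\cI_n)$, trivial outside the compact set $Q_0$. Pass to a subsequence so that, on each member of a finite cover of $Q_0$, the sets $\Lambda_n$ converge in the Hausdorff sense for the topology of locally uniform convergence. The limit sets generate a coherent ideal $\cJ$ on $\cY$, the \emph{limit ideal}, equal to $\cO_\cY$ outside $Q_0$. The local definitions agree because coherent ideals are closed under locally uniform limits. Further subsequences do not change $\cJ$. Our aim is to enlarge $\cJ$ until the sequence becomes flat.

\smallskip
\noindent\emph{Step (I). A local condition.}
Let $F$ be a finite row of members of $\cS_x$ converging to generators of $\cJ_x$. Consider the condition
\[
(*_\tau)\qquad F\text{ is $\tau$-flat at $x$, and }\ \cS_x\subset F\cA_x^{l_1}+\cA(\tau)_x .
\]
It is independent of $F$. Indeed, suppose it holds for $F$, and let $F'$ be another such row. By \eqref{exact}, every member of $\cS_x$ which is $O(\eps)$, where $\eps\ge\tau$, has the form $F\cdot O(\eps)+O(\tau)$. Choose a holomorphic matrix $G$ with $F-F'G\to0$. Then $F-F'G=F\cdot o(1)+O(\tau)$, and so $F=F'\cdot O(1)+O(\tau)$. Therefore every member of $\cS_x$ which is $O(\eps)$ has the form $F'\cdot O(\eps)+O(\tau)$. With $\eps=1$ this is the required inclusion. Applied to $F'p$, for a relation $p$ of $\lim F'$, it gives $\tau$-flatness.

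Outside $Q_0$, the condition $(*_\tau)$ holds for every $\tau$, with $F=1$.

\smallskip
\noindent\emph{Step (II). Remainders.}
Choose finitely many polydisks $P_j$, privileged for $\cO/\cJ$, whose interiors cover $Q_0$. We arrange that $P_j$ lies in a box $Q_j$ inside an open set where $\cS=\langle\Lambda\rangle$ and the $\Lambda_n$ converge. Near $Q_j$, choose finite rows $F_n$ with entries in $\Lambda_n$ converging to a row $d_1$ of generators of $\cJ$, and complete $d_1$ to a resolution \eqref{resolution}.

For large $n$ one has $B(P_j)=F_nC_1\oplus C_0$. Let $\rho_n$ be the projection to $C_0$, so that $\rho_n(g)=g-F_nc$ with $\|c\|\le C\|g\|$. Set
\[
R_{j,n}=\rho_n\big(\Lambda_n\cup\{F_np:\ p\text{ a column of }d_2\}\big),
\qquad
\sigma_n=\max_j\sup_{g\in R_{j,n}}\|g\|_{B(P_j)} .
\]
Then $\sigma_n\to0$, by the definition of $\cJ$. Moreover, for a column $p$ of $d_2$,
\begin{equation}\label{syzygy}
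\rho_n(F_np)=F_n(p-c_n)\qquad\text{with }c_n\to0 .
\end{equation}

\smallskip
\noindent\emph{Step (III). Enlarging the system.}
Suppose that $\sigma_n>0$ for all large $n$, and define
\[
\cS'=\{f\in\cA:\ \sigma f\in\cS\}\supset\cS .
\]
We claim that $\cS'=\langle\Lambda\cup\sigma^{-1}R_j\rangle$ in the interior of $P_j$. One inclusion is clear. For the other, let $f\in\cS'$ and write $\sigma f=Fa+\sum_ia_ir_i$, with $a$ bounded, $r_i\in R_j$, and $\sum_i\sup|a_i|$ bounded. Then $Fa=O(\sigma)$. Let $\tilde d_2$ have the columns $p-c_n$ of \eqref{syzygy}. By \eqref{exact}, $a=\tilde d_2b+O(\sigma)$ with $b$ bounded. The entries of $F\tilde d_2$ lie in $R_j$, so dividing by $\sigma$ proves the claim.

Thus $\cS'$ is a system for the same ideals $\cI_n$. After passing to a subsequence, it has a limit ideal $\cJ'\supset\cJ$. We show that $\cJ'\ne\cJ$.

Suppose that $\cJ'=\cJ$, and let $x$ be an interior point of some $P_j$. All limits of $\sigma^{-1}R_j$ lie in $\cJ$. Dividing by $F$ on a small privileged polydisk about $x$, we find that the elements of $R_j$ are uniformly of the form $F\cdot O(\sigma)+o(\sigma)$. With \eqref{syzygy} and the definition of $R_j$, this gives $(*_\tau)$ near $x$ for some $\tau=o(\sigma)$. Since $Q_0$ is compact, one $\tau=o(\sigma)$ works at every point of $\cY$.

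By Step (I), the condition $(*_\tau)$ then holds at every point of each closed box $Q_j$, for the row $F$ chosen there. So Lemma \ref{glue} applies on $Q_j$. Take $\tilde d_2$ from part (i). Any bounded sequence $a$ in $B(P_j)^{l_1}$ decomposes as $\tilde d_2b+c$, with $b$ bounded and $c\in C_1$. Hence $\rho(Fa)=O(\tau)$. By part (ii), any sequence $g_n\in\Lambda_n$ equals $Fa+O(\tau)$ on $P_j$ with $a$ bounded. So $\rho(g)=O(\tau)$ as well. It follows that $\sigma=O(\tau)$, a contradiction.

\smallskip
\noindent\emph{Step (IV). Conclusion.}
An increasing chain of coherent ideals, all trivial outside the compact set $Q_0$, is stationary. So Step (III) can be performed only finitely many times. We reach a system and a subsequence for which $\sigma_n=0$. Then locally $F_n$ generates $\cI_n$ and $F$ is $0$-flat. By the proof of Lemma \ref{glue} and by \eqref{split}, near any small privileged polydisk $P$ the sheaves $\cO/\cI_n$ have resolutions converging to \eqref{resolution}, and $P$ is privileged for them when $n$ is large. In particular, $F_nB(P)^{l_1}=F_nC_1$. Since $F_n$ is uniformly bounded below on $C_1$, this gives (ii).

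It also shows that the ideals $F_nB(P)^{l_1}$ converge to $d_1B(P)^{l_1}$ in the Grassmannian of $B(P)$. Furthermore, the zero sets of the $\cI_n$ eventually lie in any given neighborhood of the zero set of $\cJ$. In Douady's construction \cite[\S\,9]{Do}, the compact subspaces near a given one are parametrized precisely by their ideals in these Grassmannians, for a finite collection of arbitrarily small privileged polydisks. Therefore the subspaces defined by the $\cI_n$ converge in $D(\cY)$ to the subspace defined by $\cJ$. This is (i).
\end{proof}

\end{document}
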